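\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\dd}{{\mathbf d}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\CC}{{\mathcal C}{\mathcal C}}
\newcommand{\Pf}{{\rm Pf}}
\newcommand{\ilim}[1]{\underset{#1}{\mbox{``}\lim\mbox{''}}\,}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\title{Local cyclic homology of group Banach algebras:\\ Arbitrary discrete groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Local cyclic homology $HC^{loc}_*$ \cite{Pu1} is a homology theory for Banach algebras which is defined by explicit chain complexes, receives a Chern character from topological $K$-theory, and shares most of the formal properties of that functor. For the convolution algebra $\ell^1(\Gamma)$ of a discrete group, the Bost conjecture suggests that it should equal
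\begin{equation}
\HH_*(\Gamma)\,=\,H_*(\Gamma,Ad(\C\Gamma_{tors}))\,\simeq\,\bigoplus_{\langle v\rangle,\ v\text{ torsion}}H_*(Z(v),\C),
\end{equation}
graded by parity. Here $\C\Gamma_{tors}$ is the span of the torsion elements, the sum runs over their conjugacy classes, and $Z(v)$ is the centralizer of $v$. Puschnigg \cite{Pu} proved this, in bivariant form, for word-hyperbolic groups.

In this paper we remove every hypothesis on the group.

The calculation in \cite{Pu} rests on a controlled retraction of the Bar complex onto a Rips complex, and on the metric structure of centralizers and conjugacy classes. None of this is available in general: the homology may be nonzero in all degrees, and no growth condition on cocycles can be assumed. We use instead the action of the circle on the space of loops in $\Gamma$.

A chain $g_0\dd g_1\ldots\dd g_n$ is a cell in a space of step functions $\gamma:\R\to\Gamma$ satisfying $\gamma(t+1)=v\gamma(t)$, where $v=g_0\cdots g_n$. Connes' operator $B$ corresponds to translation in time. Wherever one has an invariant one-form $\theta$ which is positive on the translation field, the equivariant de Rham complex is contracted by the series
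\begin{equation}\label{series}
\beta\,=\,\sum_{m\geq 0}\frac{\theta\wedge(d\theta)^m}{(\iota\theta)^{m+1}}.
\end{equation}
This series acts on the analytic cyclic complex if the Pfaffians of $d\theta$ decay at a sufficiently fast exponential rate. We show that any prescribed rate can be achieved outside the set of loops which spend most of their time in a ball of some large radius. The only geometric input is that balls in a finitely generated group grow at most exponentially. The analytic cyclic complex thus localizes to loops of bounded diameter, and these compute $\HH_*(\Gamma)$. We obtain

\begin{theorem}\label{main}
For every discrete group $\Gamma$, the analytic cyclic bicomplex of $\ell^1(\Gamma)$ is naturally isomorphic to $\HH_*(\Gamma)$ in the derived ind-category. For any two discrete groups $\Gamma$ and $\Gamma'$ one has
\begin{equation}
HC^{loc}_*(\ell^1(\Gamma),\ell^1(\Gamma'))\,\simeq\,Hom_{\C}(\HH_*(\Gamma),\HH_*(\Gamma')).
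\end{equation}
In particular $HC_*^{loc}(\ell^1(\Gamma))\simeq\HH_*(\Gamma)$.
\end{theorem}

In $K$-theory this has the following consequence, the $\ell^1$-analogue of the strong Novikov conjecture.

\begin{cor}\label{nov}
For every discrete group $\Gamma$, the assembly map $K_*(B\Gamma)\to K_*(\ell^1(\Gamma))$ is rationally injective.
\end{cor}

We make no claim about surjectivity of this map, or about group $C^*$-algebras.

We now compare with earlier work. The algebraic model of Theorem \ref{main} is the calculation of Burghelea \cite{Bu} and Nistor \cite{Ni}. Besides hyperbolic groups, the theorem was known for polycyclic groups (see \cite{Pu}), and a later preprint \cite{Pu3} treats cocompact CAT(0) groups. Ji and Ogle \cite{JO} used local cyclic homology to detect, in $K$-theory, the homology classes which pair nontrivially with cocycles of subexponential growth. For finitely presented groups, Corollary \ref{nov} is asserted in Ogle's preprint \cite{Og}, which uses simplicial rapid decay algebras. We do not rely on that preprint.

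The closest recent result is OpenAI's proof of the $\ell^1$-Bass conjecture \cite{OA}: for every group, the trace of an idempotent over $\ell^1(\Gamma)$ is supported on finitely many torsion classes. That paper expresses a trace coefficient as an average of curvature Pfaffians on the same cells that we use. It makes the curvature small by smoothing on a sequence of time scales, with Hilbert--Schmidt bounds at intermediate scales and an order kernel at the last one. Sections 3 to 5 below share this strategy, for which \cite{OA} has priority, although our formulas are different and no result of \cite{OA} is used. The theorem of \cite{OA} concerns the image of one pairing in degree zero, and it puts no restriction on the class of the unit, which carries the homology of $\Gamma$. To determine the whole theory we need three further things: a single connection, controlled in all degrees, on all loops which are spread out, including those with $v=e$; a way to turn forms into bounded chain homotopies; and a controlled retraction of the remaining loops. The theorem of \cite{OA} then follows from ours (Corollary \ref{bass}).

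Some classical ideas enter as well. Formula (\ref{series}) is the usual device of equivariant localization \cite{BV}. Replacing a measure by the Gibbs measure of its mean distance function is a variant of the smoothing used by Gromov \cite{Gr} and by Besson, Courtois and Gallot \cite{BCG}. The Fock space bound in Section 5 is of the type used by Pedra and Salmhofer \cite{PS}.

Section 2 contains the algebra: the subcomplexes of bounded words, and the relation between cyclic chains and forms on loops. Section 3 describes the smoothing of measures. The connection is built in Section 4 and its curvature is estimated in Section 5. Section 6 proves the localization theorem, and Section 7 deduces the main results.

\section{Cyclic homology of group algebras}

\subsection{The harmonic projection \cite{CQ}}

Let $\Gamma$ be a group with unit $e$. We write $\Omega=\bigoplus\Omega^n$ for the algebra of noncommutative differential forms over $\C\Gamma$, with $\Omega^0=\C\Gamma$ and $\Omega^n=\widetilde{\C\Gamma}\otimes\C\Gamma^{\otimes n}$ for $n>0$. The adjoined unit $1$ is distinct from $e$. The differential is written $\dd$. A basis of $\Omega^n$ is given by the {\bf monomials}
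$$g_0\dd g_1\ldots\dd g_n\quad\text{(first kind)},\qquad \dd g_1\ldots\dd g_n\quad\text{(second kind)},$$
and $|\cdot|_1$ denotes the $\ell^1$-norm in this basis. The Hochschild, Karoubi and Connes operators are
$$b(\omega\,\dd a)=(-1)^{|\omega|}[\omega,a],\qquad \kappa(\omega\,\dd a)=(-1)^{|\omega|}\dd a\,\omega,\qquad B=\sum_{j=0}^n\kappa^j\dd\ \text{ on }\Omega^n,$$
with $b=0$ and $\kappa=1$ on $\Omega^0$. We put $\partial=b+B$ and
$$\eta=\frac1{n+1}\sum_{j=0}^n\Bigl(\frac n2-j\Bigr)\kappa^j\dd\ \text{ on }\Omega^n,\qquad P=1-b\eta-\eta b .$$
By \cite{CQ}, $P$ is the spectral projection onto $\ker(\kappa-1)^2$. The operators $P$ and $\kappa$ commute with $b$, $\dd$ and each other, and
\begin{equation}\label{cq}
\begin{gathered}
P(\kappa-1)b=P(\kappa-1)\dd=0,\qquad BP=B\kappa=B,\\
B=(n+1)P\dd\ \text{ on }\Omega^n,\qquad 1-P=\partial\eta+\eta\partial .
\end{gathered}
\end{equation}
In particular $bP$ annihilates $[\omega,a]=\pm b(\omega\,\dd a)$ and $[\omega,\dd a]=(1-\kappa)(\omega\,\dd a)$. So $bP$ is a graded trace on $\Omega$; compare \cite{GS}.

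The {\bf word} of a monomial is the list of group elements occurring in it. A monomial is {\bf subordinate} to a word $\sigma$ if its own word arises from $\sigma$ by cyclic permutations and by multiplying adjacent letters. A linear operator is called subordinate if it sends each monomial to a combination of monomials subordinate to its word. The operators $b,\dd,\kappa,B,\eta,P$ are subordinate, and their norms on $\Omega^n$ grow polynomially in $n$.

\subsection{The contribution of bounded words}

Extend a word $\sigma=(g_1,\ldots,g_n)$ periodically, and define its {\bf vertices} $x_j$, $j\in\Z$, by $x_0=e$ and $x_j=x_{j-1}g_j$. Its {\bf twist} is $v=x_n$, so that $x_{j+n}=vx_j$. For a finite set $X\subset\Gamma$ let $\Omega_X$ be the span of the monomials whose vertices satisfy $x_i^{-1}x_j\in X$ for all $i,j\in\Z$. The twist of such a monomial has finite order. Subordinate operators preserve $\Omega_X$.

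Put $c(n)=\lfloor n/2\rfloor$. For $\varrho\geq1$ let $CC_X^{(\varrho)}$ be the completion of $(\Omega_X,\partial)$ in the weighted $\ell^1$-norms which give a monomial of degree $n$ the weight
\begin{equation}\label{weights}
\frac{(2+2c(n))^{N}}{c(n)!\,\varrho^{c(n)}},\qquad N=0,1,2,\ldots
\end{equation}

The monomials of the first kind correspond bijectively to the $\Gamma$-orbits of twisted Bar simplices, via
$$[y_0,\ldots,y_n;v]\ \longmapsto\ (y_n^{-1}vy_0)\,\dd(y_0^{-1}y_1)\ldots\dd(y_{n-1}^{-1}y_n),$$
and $b$ corresponds to the simplicial boundary. Up to translation, the vertices of the monomial are the points $v^qy_i$, $q\in\Z$. For $v$ of finite order, let $\mathrm{av}$ be the operator which averages each $y_i$ over its orbit under $v^\Z$ and then antisymmetrizes. It is an idempotent chain map for $b$, and it kills every simplex with two entries in the same orbit. By \cite[Lemma 2.3]{Pu}, $1-\mathrm{av}=bh_0+h_0b$, where
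$$h_0[y_0,\ldots,y_n;v]=\sum_{i=0}^n(-1)^i[\mathrm{av}(y_0,\ldots,y_i),y_i,\ldots,y_n;v].$$
Let $\pi$ be the operator which replaces the adjoined unit by $e$, and put $\mathsf q=\mathrm{av}\circ\pi$ and $\Lambda_X=\mathsf q\,\Omega_X$. The complex $(\Lambda_X,b)$ is finite dimensional, since $\mathsf q$ vanishes on $\Omega_X$ in degrees $\geq|X|$. The union $\Lambda$ of the $\Lambda_X$ is a deformation retract of the Bar complex with coefficients in $Ad(\C\Gamma_{tors})$, so its homology is $\HH_*(\Gamma)$. The map $\mathsf q$ is natural for all group homomorphisms.

The following argument is adapted from \cite[Proposition 2.7]{Pu}.

\begin{prop}\label{bounded}
For $\varrho>4(|X|+2)$ the map $\mathsf q:CC_X^{(\varrho)}\to(\Lambda_X,b)$ is a chain homotopy equivalence.
\end{prop}

\begin{proof}
The projection $\pi$ commutes with $b$. Its kernel is contracted by
$$(1-e)\dd g_1\ldots\dd g_n\mapsto-(1-e)\dd e\,\dd g_1\ldots\dd g_n.$$
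On $\Omega_X$ the sum defining $h_0$ has at most $|X|$ nonzero terms. So there is an operator $h_1$ on $\Omega_X$, of degree one and $\ell^1$-norm at most $|X|+2$, with $1-\mathsf q=bh_1+h_1b$. The operator $h_2=(1-\mathsf q)h_1$ satisfies the same identity, and also $\mathsf qh_2=0$.

A monomial $e\,\dd g_1\ldots\dd g_n$ corresponds to a simplex with $y_n=vy_0$. Hence $\mathsf qB=0$. It follows that the operator $J=1+h_2B$ satisfies
$$bJ=b+(1-\mathsf q-h_2b)B=b+B+h_2Bb=J\partial,\qquad \mathsf qJ=\mathsf q .$$
In the norm (\ref{weights}) the operator $(h_2B)^j$ is bounded by $(1+j)^N(4(|X|+2)/\varrho)^j$. So $J$ is an isomorphism from $CC_X^{(\varrho)}$ to the same space with the differential $b$. On the latter complex $\mathsf q$ is a deformation retraction.
\end{proof}

\subsection{Differential forms on loops}

To a word $\sigma=(g_1,\ldots,g_n)$, $n\geq1$, we attach the cell
$$\Delta_\sigma=\{s\in\R^n:\ s_1\leq\ldots\leq s_n\leq s_1+1\}.$$
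Put $s_{j+n}=s_j+1$ and $t_j=s_{j+1}-s_j$. A point of $\Delta_\sigma$ defines a {\bf loop}
$$\gamma:\R\to\Gamma,\qquad\gamma(t)=x_j\ \text{ for }s_j\leq t<s_{j+1},\qquad\gamma(t+1)=v\gamma(t).$$

\begin{definition}\label{loopform}
A {\bf loop form} is a family of smooth differential forms $\alpha_\sigma$ on the cells $\Delta_\sigma$ with the following properties.
\begin{itemize}
\item[a)] $\alpha_\sigma$ is invariant under the translations $s\mapsto s+(u,\ldots,u)$.
\item[b)] $\alpha_{(g_2,\ldots,g_n,g_1)}$ pulls back to $\alpha_\sigma$ under $s\mapsto(s_2,\ldots,s_{n+1})$.
\item[c)] For $1\leq j<n$, the restriction of $\alpha_\sigma$ to the face $t_j=0$ is the form attached to the word in which $g_j,g_{j+1}$ are replaced by $g_jg_{j+1}$.
\end{itemize}
\end{definition}

The identification in c) does not change $\gamma$, and that in b) changes it by a left translation. So b) and c) hold for every construction which depends only on $\gamma$ up to left translation.

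Let $\iota$ be the contraction with $\sum\partial/\partial s_j$. Then $D=\iota-d$ is an odd derivation of square zero on loop forms. We also use loop forms with values in $\Omega$. These are taken in the ungraded tensor product, with $D$ acting on the first factor and $b,B,\dd,P$ on the second.

We denote by $\|\alpha\|$ the sum of the absolute values of the coefficients of $\alpha$, in the basis formed by the $ds_I=ds_{i_1}\wedge\ldots\wedge ds_{i_k}$ (and the monomials, if $\alpha$ has values in $\Omega$). It is a function on each cell. If one of the two forms is scalar, then $\|\alpha\wedge\alpha'\|\leq\|\alpha\|\,\|\alpha'\|$.

For a monomial $\omega$ of degree $n$, we define $\int_\omega\alpha$ as the integral over the simplex $0\leq s_1\leq\ldots\leq s_n\leq1$, oriented by $ds_1\wedge\ldots\wedge ds_n$. The integrand is $\alpha_{(g_1,\ldots,g_n)}$ if $\omega$ is of the second kind, and the restriction of $\alpha_{(g_0,\ldots,g_n)}$ to $s_0=0$ if $\omega$ is of the first kind.

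\begin{lemma}\label{stokes}
For all $\omega\in\Omega$ and all loop forms $\alpha$ one has $\int_\omega D\alpha=\int_{\partial\omega}\alpha$.
\end{lemma}

\begin{proof}
Stokes' theorem and properties b), c) give $\int_\omega d\alpha=-\int_{b\omega}\alpha$. If $\omega$ is of the second kind, then $B\omega=0$, and $\int_\omega\iota\alpha=0$ for reasons of degree. If $\omega=g_0\dd g_1\ldots\dd g_n$, then by a) the integral $\int_\omega\iota\alpha$ equals the integral of $\alpha$ over the part $0\leq s_0\leq1$ of the cell. Cut this region according to the position of the number $1$ among the $s_j$. By b), the $n+1$ pieces are the simplices of the terms $(-1)^{in}\dd g_i\ldots\dd g_n\dd g_0\ldots\dd g_{i-1}$ of $B\omega$, with these signs.
\end{proof}

\subsection{A universal closed form}

\begin{prop}\label{univ}
There is a loop form $W=\sum_kW_k$, where $W_k$ is a $k$-form with values in $\Omega^k$, such that
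\begin{equation}
DW=\partial W,\qquad\int_\omega W=P\omega\quad\text{for all }\omega\in\Omega .
\end{equation}
On the cell of a word $\sigma$ with $n$ letters, $W$ takes values in the span of the monomials subordinate to $\sigma$, and $\|W_k\|\leq k!\,C^n$ with an absolute constant $C$.
\end{prop}

\begin{proof}
Put
$$V^{(i)}=\prod_{j=i+1}^{i+n}(1\otimes g_j+ds_j\otimes\dd g_j),\qquad V=\sum_{i=1}^nt_iV^{(i)},$$
where the factors are in increasing order. This is a loop form: on the face $t_j=0$ the term $t_jV^{(j)}$ vanishes, and in the other terms two adjacent factors merge by the Leibniz rule. Let $V_k$ be its component of degree $k$. Comparing coefficients gives
\begin{equation}\label{iV}
\iota V_{k+1}=\dd V_k .
\end{equation}
Let $U^{(i)}$ be the product $V^{(i)}$ without its last factor. Then
$$dV_k=\sum_ids_i\wedge\bigl(g_iU^{(i)}_k-U_k^{(i)}g_i\bigr)=-\sum_ib\bigl(U_k^{(i)}(ds_i\otimes\dd g_i)\bigr).$$
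The $i$-th expression under $b$ is the part of $V^{(i)}_{k+1}$ which contains $ds_i$. As $bP$ is a graded trace, the image under $bP$ of each term of the expanded product does not depend on the starting index $i$. Each term of degree $k+1$ contains $k+1$ of the $ds_i$, and $\sum t_i=1$. Therefore
\begin{equation}\label{dV}
dV_k\ \text{ has values in }b\Omega,\qquad P\,dV_k=-(k+1)\,bP\,V_{k+1}.
\end{equation}
Now put $W_k=k!\,P\bigl(1-\frac k2(\kappa-1)\bigr)V_k$. By (\ref{cq}), equations (\ref{iV}) and (\ref{dV}) become $\iota W_{k+1}=BW_k$ and $-dW_k=bW_{k+1}$. This says that $DW=\partial W$.

Let $\omega$ be a monomial of degree $k$. On its simplex, the top components of the products $V^{(i)}$ are the forms $ds_1\wedge\ldots\wedge ds_k\otimes\kappa^j\omega$. If $\omega$ is of the first kind, then $j$ runs through $0,\ldots,k$, and each $t_i$ has integral $1/(k+1)!$. Since $P(\kappa-1)^2=0$, we get
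$$k!\,P\int_\omega V_k=\frac1{k+1}\sum_{j=0}^kP\kappa^j\omega=P\Bigl(1+\frac k2(\kappa-1)\Bigr)\omega,$$
and so $\int_\omega W=P\omega$. If $\omega$ is of the second kind, then $P\kappa\omega=P\omega$, and the same conclusion follows from $\sum t_i=1$.

Finally, each of the $\binom nk$ terms of $V^{(i)}_k$ can be expanded from the right by the rule $\dd g\cdot a=\dd(ga)-g\,\dd a$. This produces at most $2^k$ monomials, all subordinate to $\sigma$, and gives the bound.
\end{proof}

\section{Probability measures on finitely generated groups}

In Sections 3 to 5, $\Gamma$ has a finite symmetric generating set $S$, with word length $\ell_S$, left invariant metric $d_S$ and closed balls $B(x,r)$. We fix $h\geq1$ with
$$\sum_{z\in\Gamma}e^{-h\ell_S(z)/8}<\infty .$$
The letter $C$ denotes constants which depend only on $(\Gamma,S)$ and on some auxiliary functions chosen once and for all. Further dependence is shown by a subscript.

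For $R\geq1$ we use the truncated metric $d_R=\min(d_S/R,1)$, and extend it bilinearly to $\ell^1(\Gamma)$. Points are identified with Dirac measures. The extension satisfies the triangle inequality on probability measures, but $d_R(\mu,\mu)$ need not vanish.

For a probability measure $\mu$ with finite first moment, let $G\mu$ be the probability measure with
\begin{equation}
G\mu(y)\ \text{ proportional to }\ \exp\Bigl(-h\sum_x\mu(x)d_S(x,y)\Bigr).
\end{equation}
It has exponential tails, and $G$ commutes with left translations.

\begin{lemma}\label{gibbs}
\begin{itemize}
\item[a)] If $\mu(B(x,r))\geq\frac34$, then
\begin{gather*}
\sum_zG\mu(z)d_S(x,z)\leq6r+C,\qquad\sum_zG\mu(z)d_S(x,z)^2\leq36r^2+C,\\
\sum_z\sqrt{G\mu(z)}\leq|B(x,6r)|+C .
\end{gather*}
\item[b)] For every $\mu$ one has $d_R(\mu,G\mu)\leq25\,d_R(\mu,\mu)+C/R$.
\end{itemize}
\end{lemma}

\begin{proof}
If $d_S(x,z)\geq6r$, then
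$$\sum_{x'}\mu(x')\bigl(d_S(x',z)-d_S(x',x)\bigr)\geq\tfrac34(d_S(x,z)-2r)-\tfrac14d_S(x,z)\geq\tfrac14d_S(x,z).$$
Hence $G\mu(z)\leq G\mu(z)/G\mu(x)\leq e^{-hd_S(x,z)/4}$ for such $z$, which gives a).

For b) we may assume that $a=d_R(\mu,\mu)<\frac14$. Choose $x$ with $d_R(x,\mu)\leq a$. By Markov's inequality, a) applies with $r=4aR$. So $d_R(x,G\mu)\leq24a+C/R$, and b) follows.
\end{proof}

Fix a smooth function $\psi_0:\R\to[0,1]$ which equals $1$ on $(-\infty,\frac18]$ and $0$ on $[\frac15,\infty)$. For a probability measure $p$ with finite first moment put
\begin{equation}
\Phi(p)=\psi_0(d_R(p,p))\,\sqrt{Gp}\ \in\ \ell^2(\Gamma).
\end{equation}

\begin{lemma}\label{phi}
One has $|\Phi(p)|_2\leq1$ and $|\Phi(p)|_1\leq C_R$. The partial derivatives $\Phi_y=\partial\Phi/\partial p(y)$ satisfy $|\Phi_y(p)|_2\leq CR$ for all $y\in\Gamma$.
\end{lemma}

\begin{proof}
We may assume that $d_R(p,p)<\frac14$. Then $p(B(x,R))\geq\frac34$ for some $x$, and Lemma \ref{gibbs} a) gives the bound on $|\Phi(p)|_1$. The derivative of the cutoff factor is bounded by $C$. The derivative of $\sqrt{Gp}$ is the function
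$$z\mapsto-\frac h2\sqrt{Gp(z)}\Bigl(d_S(y,z)-\sum_{z'}Gp(z')d_S(y,z')\Bigr).$$
Its squared norm is $h^2/4$ times the variance of $d_S(y,\cdot)$ under $Gp$. This function is $1$-Lipschitz, so its variance is at most $\sum_zGp(z)d_S(x,z)^2\leq CR^2$.
\end{proof}

\section{Controlled connections on the loop space}

From now on all inequalities are meant at each point of each cell $\Delta_\sigma$. We write $\ell=\sum_{j=1}^n\ell_S(g_j)$ for the {\bf length} of $\sigma$. No constant depends on $\sigma$ or on the point.

\subsection{Smoothed loops}

Fix an even smooth probability density $w$, supported in $[-3,3]$, with $w\geq\frac15$ on $[-2,2]$. Put $w_\tau(t)=w(t/\tau)/\tau$. For $0<\tau\leq1$ define
$$\mu^\tau_u=\int_\R w_\tau(u-t)\,\delta_{\gamma(t)}\,dt,\qquad p^\tau_u=G\mu_u^\tau,\qquad E(\tau)=\int_0^1d_R(\gamma(u),\mu^\tau_u)\,du .$$
On a fixed cell, $y\mapsto\sum_x\mu_u^\tau(x)d_S(x,y)-\ell_S(y)$ is a smooth function of $(u,s)$ with values in $\ell^\infty(\Gamma)$. So $p^\tau_u$ is $e^{-h\ell_S}$ times such a function, and by the same argument $\Phi(p_u^\tau)$ is $e^{-h\ell_S/2}$ times such a function. This justifies the differentiations below.

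The function $E(\tau)$ is a loop form of degree zero. It measures how far the loop moves in time $\tau$. We have
\begin{equation}\label{E}
E(\tau)\leq3\tau\ell/R,\qquad\|dE(\tau)\|\leq2\ell/R .
\end{equation}
The first inequality follows from $\int_0^1d_S(\gamma(u),\gamma(u+t))\,du\leq|t|\ell$. The second follows from
$$\frac{\partial E(\tau)}{\partial s_i}=2\int w_\tau(s_i-t)\bigl(d_R(x_{i-1},\gamma(t))-d_R(x_i,\gamma(t))\bigr)\,dt.$$

Consider the $1$-periodic function $e_\tau(u)=d_R(\gamma(u),p_u^\tau)+d_R(\gamma(u),Gp_u^\tau)$. Apply Lemma \ref{gibbs} b) twice, using $d_R(\mu,\mu)\leq2d_R(\gamma(u),\mu)$. This gives a constant $c_0\geq1$, depending only on $(\Gamma,S)$, such that
\begin{equation}\label{err}
\int_0^1e_\tau(u)\,du\leq c_0\bigl(E(\tau)+1/R\bigr).
\end{equation}

We use two types of smoothed loops $F$, each with a $\Gamma$-invariant symmetric bilinear form:
\begin{itemize}
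\item[(I)] $F(u)=p_u^\tau\in\ell^1(\Gamma)$, with $\langle\cdot,\cdot\rangle=-d_R(\cdot,\cdot)$;
\item[(II)] $F(u)=\Phi(p^\tau_u)\in\ell^2(\Gamma)$, with the scalar product.
\end{itemize}
In both cases $F(u+1)=vF(u)$. For $r>0$ let $K_r(t)=\int_{-\infty}^tw_r-1_{\{t>0\}}$. This function is odd almost everywhere, bounded by $\frac12$, and supported in $[-3r,3r]$. Define the loop form
\begin{equation}
\theta[F,r]=\int_0^1\!\!\int_\R K_r(u-u')\,\langle F(u),dF(u')\rangle\,du'\,du ,
\end{equation}
where $d$ is the differential in the variables $s_j$. Since $\iota\,dF(u')=-\partial F/\partial u'$, integration by parts gives
\begin{equation}\label{signal}
\begin{aligned}
\iota\theta[F,r]&=\int_0^1\Bigl(\langle F(u),F(u)\rangle-\int_\R w_r(u-u')\langle F(u),F(u')\rangle\,du'\Bigr)du\\
&=\frac12\int_0^1\!\!\int_\R w_r(u-u')\,\langle F(u)-F(u'),F(u)-F(u')\rangle\,du'\,du .
\end{aligned}
\end{equation}
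For type (II) this is never negative.

\subsection{The connection}

Put
$$a_0=\frac1{150c_0},\qquad a_1=\frac{a_0^2}{640c_0},\qquad a_2=\frac{a_1}{12(4c_0)^5}.$$
Let $M\geq2$ be a parameter such that $R=M^3\geq8c_0/a_2$. Write $\tau_j=M^{-j}$ and $E_j=E(\tau_j)$. Fix a smooth function $\psi:\R\to[0,1]$ which equals $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$. For $j\geq0$ put
$$\begin{aligned}
\theta_j^{I}&=\theta[p^{\tau_{j+1}},\tau_j],&\qquad\chi^I_j&=\psi\bigl((E_j-4c_0E_{j+1})/a_2\bigr),\\
\theta_j^{II}&=\theta[\Phi(p^{\tau_j}),1],&\chi_j^{II}&=\psi(E_{j+4}/a_2).
\end{aligned}$$
Let $r_0\geq2$ be an integer, to be chosen in terms of $M$, and put $\theta^\infty=\theta[\Phi(p^1),r_0]$. Our connection is
\begin{equation}
\theta=\sum_{j\geq0}\bigl(\chi^I_j\theta^I_j+\chi_j^{II}\theta_j^{II}\bigr)+\theta^\infty .
\end{equation}
The forms of type (I) detect loops whose spread grows quickly from one time scale to the next. Those of type (II) detect loops whose spread grows slowly. The last term detects twists of large order.

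By (\ref{E}), on a given cell
\begin{equation}\label{active}
\chi^I_j\not\equiv0\ \Longrightarrow\ \tau_j\ell\geq a_2R/3,\qquad\chi_j^{II}\not\equiv0\ \Longrightarrow\ \tau_j\ell\geq a_2RM^4/3 .
\end{equation}
In particular only indices $j\leq\log_2\ell$ contribute.

\begin{prop}\label{positive}
If $r_0$ is large enough in terms of $M$, then $\iota\theta\geq a_2/2$ at every point where $E_0\geq a_0$ or where the order of the twist is at least $r_0$ (possibly infinite).
\end{prop}

\begin{proof}
{\bf Step 1.} By (\ref{signal}), (\ref{err}) and the triangle inequality,
$$\iota\theta^I_j\geq E_j-4c_0(E_{j+1}+1/R).$$
This is at least $a_2/2$ wherever $\chi_j^I\neq0$. So every summand of $\theta$ has nonnegative contraction, and it suffices to find one whose contraction is at least $a_2/2$.

\medskip\noindent{\bf Step 2.} Suppose that $E_0\geq a_0$. If some $\chi^I_j$ equals $1$, we are done. Otherwise $E_{i+1}\geq E_i/(4c_0)-2a_2$ for all $i$. Let $j$ be the least index with $E_j\leq a_1$. It exists by (\ref{E}), and $j\geq1$. Five applications of the last inequality, starting from $E_{j-1}>a_1$, give
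$$E_{j+4}\geq a_1/(4c_0)^5-10a_2=2a_2 .$$
Hence $\chi^{II}_j=1$.

Write $\tau=\tau_j$ and consider the probability measure $w(u-u')\,du'\,du$ on $[0,1]\times\R$. As $E_0\geq a_0$, the event $d_R(\gamma(u),\gamma(u'))\geq a_0/2$ has probability at least $a_0/2$. By (\ref{err}) we have $\int_0^1e_\tau\leq2c_0a_1$. So the event that $e_\tau(u)$ or $e_\tau(u')$ exceeds $a_0/40$ has probability at most $160c_0a_1/a_0=a_0/4$.

Take $(u,u')$ in the first event and not in the second. The factor $\psi_0$ equals $1$ at both $p_u^\tau$ and $p^\tau_{u'}$. The open $d_R$-balls of radius $a_0/4$ about $\gamma(u)$ and $\gamma(u')$ are disjoint, and they carry at least $\frac9{10}$ of the mass of $Gp_u^\tau$ and of $Gp^\tau_{u'}$ respectively. Therefore
$$|\Phi(p^\tau_u)-\Phi(p^\tau_{u'})|_2\geq\sqrt{9/10}-\sqrt{1/10}>\tfrac12 .$$
By (\ref{signal}), $\iota\theta_j^{II}\geq a_0/32\geq a_2/2$.

\medskip\noindent{\bf Step 3.} Suppose that $E_0<a_0$ and that $v$ has order at least $r_0$. Let $F=\Phi(p^1)$. By (\ref{err}), $\int_0^1d_R(p^1_u,p^1_u)\,du\leq4c_0a_0<\frac1{16}$. Hence $\int_0^1|F(u)|_2^2\,du\geq\frac12$. On the other hand
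$$\int_\R w_{r_0}(u-u')F(u')\,du'=\int_0^1\sum_{q\in\Z}w_{r_0}(u-u'-q)\,v^qF(u')\,du'.$$
At most $7r_0$ consecutive integers $q$ contribute, so each group element occurs at most $7$ times among the $v^q$. As $|F|_1\leq C_R$, all entries of this vector are bounded by $C_R/r_0$. Using $|F|_1\leq C_R$ once more in (\ref{signal}), we get $\iota\theta^\infty\geq\frac12-C_R/r_0$. This is at least $\frac14$ for large $r_0$.
\end{proof}

We fix such an $r_0=r_0(M)$.

\section{Norm estimates for the curvature}

For a scalar two-form $\omega$ and $T>0$ we have $\|e^{T\omega}\|=\sum_mT^m\|\omega^m\|/m!$. This quantity is increasing in $T$, and $\|e^{\omega+\omega'}\|\leq\|e^\omega\|\,\|e^{\omega'}\|$. So the summands of $d\theta$ can be estimated one at a time.

\begin{prop}\label{curv}
Let $T>0$ and $0<\tau\leq1$.
\begin{itemize}
\item[a)] If $F=p^\tau$ and $r\leq1$, then $\|\theta[F,r]\|\leq C\ell$ and
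$$\|e^{Td\theta[F,r]}\|\leq\exp\Bigl(C\,\bigl(T\ell^2r^{1/2}/\tau\bigr)^{2/5}\Bigr).$$
\item[b)] If $F=\Phi(p^\tau)$ and $r\geq1$, then $\|\theta[F,r]\|\leq C_rR\ell$ and
$$\|e^{Td\theta[F,r]}\|\leq\exp\Bigl(C_r\,\bigl(TR^2\ell^2/\tau\bigr)^{1/3}\Bigr).$$
\end{itemize}
\end{prop}

\begin{proof}
We fix a point of a cell, omit the superscript $\tau$, and write $\omega=d\theta[F,r]$.

\medskip\noindent{\bf Step 1.} Equip $\Xi=[0,1]\times\Gamma$ with the probability measure $\nu=p_u(y)\,du$. For $\xi=(u,y)$ let $\alpha_\xi=\sum_i\alpha_i(\xi)ds_i$ be the differential of $h\sum_x\mu_u(x)d_S(x,y)$. Explicitly,
$$\alpha_i(u,y)=h\sum_{q\in\Z}w_\tau(u-s_i-q)\bigl(d_S(v^qx_{i-1},y)-d_S(v^qx_i,y)\bigr).$$
The difference in parentheses is bounded by $\ell_S(g_i)$. Hence
$$\|\alpha_i\|_{L^1(\nu)}\leq h\ell_S(g_i),\qquad\|\alpha_i\|_{L^2(\nu)}\leq C\ell_S(g_i)\tau^{-1/2},$$
and therefore
\begin{equation}\label{sumI}
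\sum_{|I|=2m}\ \prod_{i\in I}\|\alpha_i\|_{L^2(\nu)}\leq\frac{(C\ell^2/\tau)^m}{(2m)!}.
\end{equation}
The definition of $G$ gives $dp_u=\sum_yp_u(y)(p_u-\delta_y)\,\alpha_{(u,y)}$. So in both cases
$$dF(u)=\sum_yp_u(y)f(u,y)\,\alpha_{(u,y)}.$$
In case a), $f(u,y)=p_u-\delta_y$ satisfies $|f|_1\leq2$. In case b), $f(u,y)=\sum_zp_u(z)\Phi_z(p_u)-\Phi_y(p_u)$ satisfies $|f|_2\leq CR$ by Lemma \ref{phi}. The bounds on $\|\theta[F,r]\|$ follow. Moreover
\begin{equation}\label{kernel}
\omega=\iint k(\xi,\xi')\,\alpha_\xi\wedge\alpha_{\xi'}\,d\nu\,d\nu,\qquad k(\xi,\xi')=\sum_{q\in\Z}K_r(u-u'-q)\langle f(\xi),v^qf(\xi')\rangle,
\end{equation}
and the kernel $k$ is antisymmetric.

\medskip\noindent{\bf Step 2.} In case a) the kernel is bounded by $C$, and it vanishes unless $u-u'$ is within $3r$ of an integer. So it defines a skew-symmetric operator $\mathcal K$ on $L^2(\nu)$ with $\|\mathcal K\|_{HS}^2\leq Cr$. The coefficient of $ds_I$ in $\omega^m/m!$ is $2^m\Pf\bigl((\alpha_i,\mathcal K\alpha_j)_{L^2(\nu)}\bigr)_{i,j\in I}$. Let $\mathcal K_I$ be the compression of $\mathcal K$ to a $2m$-dimensional subspace containing the $\alpha_i$, $i\in I$. By Hadamard's inequality and the inequality of the means, the coefficient is bounded by
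$$2^m|\det\mathcal K_I|^{1/2}\prod_{i\in I}\|\alpha_i\|_{L^2(\nu)}\leq2^m\Bigl(\frac{Cr}{2m}\Bigr)^{m/2}\prod_{i\in I}\|\alpha_i\|_{L^2(\nu)} .$$
With (\ref{sumI}) this gives
\begin{equation}\label{typeI}
\|\omega^m\|/m!\leq(C\ell^2r^{1/2}/\tau)^m/(m!)^{5/2}.
\end{equation}

\medskip\noindent{\bf Step 3.} In case b) we first bound the Pfaffians of $k$. On the interval $0<t<1$, the function $K_r(t-q)$ is the restriction of a smooth compactly supported function, and it vanishes for all but finitely many $q$. So on this interval
$$K_r(t-q)=\int e^{i\zeta t}m_q(\zeta)\,d\zeta,\qquad\sum_q\|m_q\|_{L^1}\leq C_r .$$
Inserting this into (\ref{kernel}), we find vectors $A(\xi)$ and $A'(\xi)$ of norm at most $C_rR$, in the Hilbert space $\bigoplus_qL^2(|m_q|d\zeta;\ell^2(\Gamma))$, such that
$$k(\xi,\xi')=\langle A(\xi),A'(\xi')\rangle\qquad\text{whenever }0<u'<u<1 .$$
On the fermionic Fock space over this Hilbert space, let $\mathsf c(\xi)$ be the sum of the annihilation operator of $A(\xi)$ and the creation operator of $A'(\xi)$. It has norm at most $2C_rR$. If $u_1>\ldots>u_{2m}$, then by Wick's formula $\Pf(k(\xi_i,\xi_j))$ is the vacuum expectation of $\mathsf c(\xi_1)\cdots\mathsf c(\xi_{2m})$. Reordering the points only changes the sign of the Pfaffian. Hence
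$$|\Pf(k(\xi_i,\xi_j))_{1\leq i,j\leq2m}|\leq(C_rR)^{2m}\qquad\text{almost everywhere on }\Xi^{2m}.$$

\medskip\noindent{\bf Step 4.} Expanding the $m$-th power of (\ref{kernel}) and antisymmetrizing gives
$$\frac{\omega^m}{m!}=\frac{2^m}{(2m)!}\int_{\Xi^{2m}}\Pf(k(\xi_i,\xi_j))\ \alpha_{\xi_1}\wedge\ldots\wedge\alpha_{\xi_{2m}}\,d\nu^{2m}.$$
The coefficient of $ds_I$ in the wedge product is $\det(\alpha_i(\xi_j))_{i\in I,\,j\leq2m}$. The integral of its square is $(2m)!$ times the Gram determinant of the $\alpha_i$, $i\in I$, and so is at most $(2m)!\prod_{i\in I}\|\alpha_i\|^2_{L^2(\nu)}$. By the Cauchy--Schwarz inequality, Step 3 and (\ref{sumI}),
\begin{equation}\label{typeII}
\|\omega^m\|/m!\leq(C_rR^2\ell^2/\tau)^m/((2m)!)^{3/2}\leq(C_rR^2\ell^2/\tau)^m/(m!)^3 .
\end{equation}
The proposition follows from (\ref{typeI}), (\ref{typeII}) and the inequality $\sum_mx^m/(m!)^a\leq\exp(a\,x^{1/a})$, valid for $x\geq0$ and $a\geq1$.
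\end{proof}

\begin{cor}\label{primitive}
Let $\epsilon,\delta>0$. For sufficiently large $M$ there is an odd loop form $\beta$ with the following properties.
\begin{itemize}
\item[a)] The closed form $\Theta=1-D\beta$ is supported in the set where the twist has order less than $r_0$ and $E_0\leq2a_0$.
\item[b)] There is a constant $C'$, depending on $M,\epsilon,\delta$, such that the homogeneous components satisfy
$$\|\Theta_{2m}\|+\|\beta_{2m+1}\|\leq C'\,m!\,\epsilon^m\,e^{\delta\ell}\qquad\text{for all }m\geq0 .$$
\end{itemize}
\end{cor}

\begin{proof}
Put $T=2/(a_2\epsilon)$. We estimate the factors of $e^{Td\theta}$. By Proposition \ref{curv}, the terms $\chi_j^Id\theta_j^I$ and $\chi_j^{II}d\theta^{II}_j$ contribute to $\log\|e^{Td\theta}\|$ at most
$$C\ell\Bigl(\frac{T^2M^2}{\tau_j\ell}\Bigr)^{1/5}\qquad\text{and}\qquad C\ell\Bigl(\frac{TR^2}{\tau_j\ell}\Bigr)^{1/3}$$
respectively. We sum these geometric progressions over the indices allowed by (\ref{active}). As $R=M^3$, the total is at most
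$$C\ell\bigl((T^2/M)^{1/5}+(T/M)^{1/3}\bigr).$$
Here $C$ does not depend on $M$. Choose $M$ so large that this is at most $\delta\ell/2$.

The other factors grow subexponentially in $\ell$. The term $d\theta^\infty$ contributes at most $C_{M,T}\,\ell^{2/3}$. Each of the $O(\log(2+\ell))$ terms $d\chi_j\wedge\theta_j$, of either type, has square zero. By (\ref{E}) it contributes at most $\log(1+C_{M,T}\,\ell^2)$. Also $\|\theta\|\leq C_M\ell\log(2+\ell)$. Altogether
\begin{equation}\label{total}
(1+\ell)\,\|\theta\|\,\|(d\theta)^m\|\leq C'\,m!\,T^{-m}e^{\delta\ell}.
\end{equation}

Put $\chi=\psi(E_0/a_0)$ on the cells whose twist has order less than $r_0$, and $\chi=1$ on all other cells. By Proposition \ref{positive}, $\iota\theta\geq a_2/2$ on the support of $\chi$. Near this support, the closed even form $D\theta=\iota\theta-d\theta$ is therefore invertible, and
$$\beta_0=\frac{\theta}{D\theta}=\sum_m\frac{\theta\wedge(d\theta)^m}{(\iota\theta)^{m+1}}$$
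satisfies $D\beta_0=1$. Put $\beta=\chi\beta_0$. Then $\Theta=1-\chi+d\chi\wedge\beta_0$, which proves a). Assertion b) follows from (\ref{total}) and $\|d\chi\|\leq C\ell$.
\end{proof}

\section{Local cyclic homology of group Banach algebras}

\subsection{Local cyclic cohomology \cite{Pu1}}

We use the definitions of \cite[Section 6.1]{Pu}. For a Banach algebra $A$, the complex $CC^{(\varrho)}(A)$ is the completion of the cyclic bicomplex in the projective tensor norms with the weights (\ref{weights}). The analytic cyclic bicomplex is the ind-complex
$$\CC^\omega(A)=\ilim{K,\varrho}CC^{(\varrho)}(A_K).$$
Here $K$ runs through the compact subsets of the open unit ball, and $A_K$ is the completion of the subalgebra generated by $K$ in the largest submultiplicative seminorm which is at most $1$ on $K$.

For a Fr\'echet complex $L$ and an ind-complex $Y=\ilim{i}Y_i$, write $[L,Y]=\varinjlim[L,Y_i]$ for the homotopy classes of chain maps. A morphism has weakly contractible cone if and only if it induces bijections on all the groups $[L,-]$. We call such a morphism a {\bf weak equivalence}. Filtered colimits of weak equivalences are weak equivalences. The derived ind-category is obtained by inverting the weak equivalences, and $HC^{loc}_*(A,A')$ is the graded group of morphisms from $\CC^\omega(A)$ to $\CC^\omega(A')$ in it.

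For finitely generated $\Gamma$ and $\lambda>1$, let $\ell^1_\lambda(\Gamma)$ be the $\ell^1$-algebra with weight $\lambda^{\ell_S}$. The norms of $CC^{(\varrho)}(\ell^1_\lambda(\Gamma))$ are weighted $\ell^1$-norms, in which a monomial of length $\ell$ has $\lambda^\ell$ times the weight (\ref{weights}). We need two results of Puschnigg.

\begin{theorem}\label{known}
\begin{itemize}
\item[a)] {\rm(\cite{Pu2}; see \cite[Lemma 6.2]{Pu})} For finitely generated $\Gamma$, the canonical morphism
$$\ilim{\lambda\to1,\,\varrho\to\infty}CC^{(\varrho)}(\ell^1_\lambda(\Gamma))\longrightarrow\CC^\omega(\ell^1(\Gamma))$$
is a weak equivalence.
\item[b)] {\rm(A case of the Limit Theorem of \cite{Pu1})} Let $A$ be a separable Banach algebra with the approximation property. Let $A_1\subset A_2\subset\ldots$ be closed subalgebras with dense union. Then $\ilim{i}\CC^\omega(A_i)\to\CC^\omega(A)$ is a weak equivalence.
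\end{itemize}
\end{theorem}

\subsection{Localization to bounded words}

Let $\Gamma$ be finitely generated. The form $\Theta$ lives on loops which spend most of their time in a ball. We now shrink the time spent elsewhere to zero. Let $U$ be the open part of the cells where the twist has order less than $r_0$ and $E_0<3a_0$.

\begin{lemma}\label{retract}
There are a finite set $X\subset\Gamma$, depending on $M$, and smooth maps
$$\Psi:[0,1]\times(U\cap\Delta_\sigma)\to\Delta_\sigma,$$
compatible with the translations and identifications of Definition \ref{loopform}, with the following properties.
\begin{itemize}
\item[a)] $\Psi_0$ is the inclusion, and $\Psi_1^*W$ takes values in $\Omega_X$.
\item[b)] On the cell of a word with $n$ letters, $\|\Psi^*W_k\|\leq C_M\,C^n\,k!$, where $C$ is an absolute constant.
\end{itemize}
\end{lemma}

\begin{proof}
{\bf Step 1.} At a point of $U$ there is $u\in[0,1]$ with $d_R(\gamma(u),\mu_u^1)<3a_0\leq\frac1{50}$. Put $x=\gamma(u)$. Since $w\geq\frac15$ on $[-2,2]$, we have $\gamma(t)\in B(x,R)$ for all $t\in[0,2]$ outside a set of measure at most $\frac1{10}$. For some $t$, both $\gamma(t)$ and $v\gamma(t)$ lie in this ball. So $d_S(x,vx)\leq2R$, and the orbit $v^\Z x$ lies in $B(x,2r_0R)$.

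Let $\bar\mu$ be the mean of $\delta_{\gamma(t)}$ over a full period of $\gamma$. It is $v$-invariant. Put $R_1=(2r_0+2)R$. Then $\bar\mu(B(y,R_1))\geq\frac9{10}$ for all $y\in B(x,R)$. Fix a smooth $\psi_1:\R\to[0,1]$ which equals $0$ on $(-\infty,\frac35]$ and $1$ on $[\frac9{10},\infty)$, and put
$$\zeta(y)=\psi_1\bigl(\bar\mu(B(y,R_1))\bigr),\qquad Z=\int_0^1\zeta(\gamma(t))\,dt\geq\tfrac9{10}.$$
The set $Y=\{y:\bar\mu(B(y,R_1))>\frac12\}$ is $v$-invariant. It has diameter at most $2R_1$, because any two of these balls meet. If $y\notin Y$, then $\zeta(y)$ vanishes in a neighbourhood of the given point. We take $X=B(e,2R_1)$.

\medskip\noindent{\bf Step 2.} Let $\varphi$ be the primitive of $\zeta(\gamma(t))/Z$ which satisfies $\int_0^1(\varphi(t)-t)\,dt=0$. Then $\varphi(t+1)=\varphi(t)+1$. Put
$$s'_j=\varphi(s_j),\qquad\Psi(z,s)=(1-z)s+zs'.$$
The function $\varphi$ depends only on $\gamma$ up to left translation, and its normalization makes $s\mapsto s'$ commute with translations in time. This gives the asserted compatibility. In coordinates,
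\begin{equation}\label{coords}
t'_j=\zeta(x_j)t_j/Z,\qquad\sum_{j=1}^nt_j(s'_j+s'_{j+1})=\sum_{j=1}^nt_j(s_j+s_{j+1}).
\end{equation}
So $\Psi$ is smooth. Near the given point, $\Psi_1$ maps into the face on which $t_j=0$ for all $j$ with $x_j\notin Y$. The vertices of the word of this face lie in a translate of $Y$. Now a) follows from Proposition \ref{univ}.

\medskip\noindent{\bf Step 3.} Use the coordinates $s_1,t_1,\ldots,t_{n-1}$. The matrices which relate them to $s_1,\ldots,s_n$ have all their minors in $\{0,\pm1\}$. So this change of coordinates alters norms of forms by a factor of at most $2^n$. By (\ref{coords}),
$$\Psi^*dt_j=\bigl(1-z+z\zeta(x_j)/Z\bigr)dt_j+zt_j\,d\bigl(\zeta(x_j)/Z\bigr)+(t_j'-t_j)\,dz .$$
At most $|X|$ of the forms $d(\zeta(y)/Z)$, $y\in\Gamma$, are nonzero at a given point. Counting also $dz$ and the row $\Psi^*ds_1$, we see that the Jacobian of $\Psi$ is the sum of a diagonal matrix with entries in $[0,2]$ and a matrix of rank at most $|X|+2$. By (\ref{coords}), the entries of the second matrix are bounded by a polynomial in $n$.

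Expand a minor of the Jacobian multilinearly in its rows. The terms with more than $|X|+2$ rows from the second matrix vanish. So the minor is at most $2^n$ times a polynomial in $n$ which depends only on $M$, and hence at most $C_M3^n$. There are at most $2^{n+1}$ minors for each choice of rows. Together with Proposition \ref{univ} this proves b).
\end{proof}

\begin{theorem}\label{local}
Let $\lambda>1$ and $\varrho\geq1$. There are a finite set $X\subset\Gamma$, a number $\varrho_1\geq\varrho$, and subordinate operators $\Pi:\Omega\to\Omega_X$ and $H:\Omega\to\Omega$ such that
\begin{equation}\label{homotopy}
1-\Pi=\partial H+H\partial .
\end{equation}
Both extend to continuous maps $CC^{(\varrho)}(\ell^1_\lambda(\Gamma))\to CC^{(\varrho_1)}(\ell^1_{\sqrt\lambda}(\Gamma))$.
\end{theorem}

\begin{proof}
Put $\delta=\frac12\log\lambda$. The number $\epsilon$ is chosen in Step 2. Take $M,\beta,\Theta$ from Corollary \ref{primitive}, and $X,\Psi$ from Lemma \ref{retract}.

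\medskip\noindent{\bf Step 1.} On $U$ let $W'=\int_0^1\iota_{\partial/\partial z}\Psi^*W\,dz$. The homotopy formula for $d$, the equivariance of $\Psi$ and the equation $DW=\partial W$ give
$$DW'+\partial W'=W-\Psi_1^*W .$$
Since $\Theta$ is supported in $U$, the form $A=\beta\wedge W+\Theta\wedge W'$ is a loop form. As $\beta$ is odd, and $\Theta$ is even and closed,
$$DA+\partial A=(1-\Theta)\wedge W+\Theta\wedge(W-\Psi_1^*W)=W-\Theta\wedge\Psi_1^*W .$$
Define
$$\Pi\omega=\int_\omega\Theta\wedge\Psi_1^*W,\qquad H\omega=\eta\omega+\int_\omega A .$$
These operators are subordinate, and $\Pi$ takes values in $\Omega_X$. Equation (\ref{homotopy}) follows from Lemma \ref{stokes}, Proposition \ref{univ} and (\ref{cq}).

\medskip\noindent{\bf Step 2.} The operator $\eta$ is continuous, since it is subordinate, of degree one, and polynomially bounded. Let $\omega$ be a monomial of degree $n$ and length $\ell$, and consider one of the three integrals
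$$\int_\omega\Theta\wedge\Psi_1^*W,\qquad\int_\omega\beta\wedge W,\qquad\int_\omega\Theta\wedge W'.$$
Its component in $\Omega^k$ involves $\Theta_{2m}$ or $\beta_{2m+1}$ for a single $m$, with $|n-k-2m|\leq1$. The simplex has volume $1/n!$. So this component has $\ell^1$-norm at most
$$C'\,C^n\,\frac{k!\,m!}{n!}\,\epsilon^me^{\delta\ell}.$$
Here and below $C'$ may depend on all the parameters, while $C$ is absolute. The monomials which occur have length at most $\ell$.

Now take the norm of this component in the target, divided by the norm of $\omega$ in the source, both with $N=0$. The factor $e^{\delta\ell}$ is cancelled by $\lambda^{-\ell/2}$. We have $|c(n)-c(k)-m|\leq1$, $k!\leq C^kc(k)!^2$ and $n!\geq c(n)!^2$. So the quotient is at most
$$C'\,C^n\,\frac{c(k)!\,m!}{c(n)!}\,\epsilon^m\varrho^{c(n)}\varrho_1^{-c(k)}\ \leq\ C'\,(C_1\varrho\epsilon)^m\,(C_1\varrho/\varrho_1)^{c(k)},$$
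with an absolute constant $C_1\geq1$. Since $C_1$ does not depend on $M$, we may choose $\epsilon=1/(2C_1\varrho)$ and $\varrho_1=2C_1\varrho$. The quotient is then at most $C'2^{-c(n)}$. Its sum over $k\leq n+1$ stays bounded in $n$ after multiplication by any polynomial in $k$. All the norms are weighted $\ell^1$-norms, so this proves continuity.
\end{proof}

For any group $\Gamma$ put $\mathcal E(\Gamma)=\ilim{X,\varrho}CC_X^{(\varrho)}$.

\begin{cor}\label{fg}
For finitely generated $\Gamma$, the inclusions $\Omega_X\subset\Omega$ induce a weak equivalence
$$\mathcal E(\Gamma)\longrightarrow\ilim{\lambda\to1,\,\varrho\to\infty}CC^{(\varrho)}(\ell^1_\lambda(\Gamma)).$$
\end{cor}

\begin{proof}
On each $\Omega_{X'}$ the length of a monomial of degree $n$ is $O(n+1)$. So the factor $\lambda^\ell$ can be absorbed by enlarging $\varrho$, and the morphism is well defined.

Let $f:L\to CC^{(\varrho)}(\ell^1_\lambda(\Gamma))$ be a chain map, and choose $\Pi$ and $H$ for $(\lambda,\varrho)$ by Theorem \ref{local}. In the ind-complex, $f$ is homotopic to $\Pi f$, which factors through $CC_X^{(\varrho_1)}$. This proves surjectivity on $[L,-]$.

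Now let $f:L\to CC_{X'}^{(\varrho_0)}$ become nullhomotopic in $CC^{(\varrho)}(\ell^1_\lambda(\Gamma))$, where $\varrho\geq\varrho_0$. Then $\Pi f$ is nullhomotopic in $CC^{(\varrho_1)}_X$. As $H$ is subordinate, it preserves $\Omega_{X'}$. So $Hf$ is a homotopy between $f$ and $\Pi f$ in $CC^{(\varrho_1)}_{X\cup X'}$. This proves injectivity.
\end{proof}

\section{Main results}

We regard a $\Z/2\Z$-graded vector space as the formal inductive limit of its finite dimensional graded subspaces, with zero differential.

\begin{theorem}\label{derived}
For every discrete group $\Gamma$ there is an isomorphism
$$\HH_*(\Gamma)\ \overset{\simeq}{\longrightarrow}\ \CC^\omega(\ell^1(\Gamma))$$
in the derived ind-category. It is natural for all group homomorphisms.
\end{theorem}

\begin{proof}
If $K=\frac12X$, then the elements of $X$ have norm at most $2$ in $\ell^1(\Gamma)_K$. So the inclusions $\Omega_X\subset\Omega$ define a morphism on the right of the natural diagram
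\begin{equation}\label{zigzag}
\ilim{X}\Lambda_X\ \overset{\mathsf q}{\longleftarrow}\ \mathcal E(\Gamma)\ \longrightarrow\ \CC^\omega(\ell^1(\Gamma)).
\end{equation}
The left arrow is a weak equivalence by Proposition \ref{bounded}. The $\Lambda_X$ are cofinal among the finite dimensional subspaces of $\Lambda$, and a complex of vector spaces is homotopy equivalent to its homology. Hence the left hand term is canonically isomorphic to $\HH_*(\Gamma)$ in the homotopy category.

For finitely generated $\Gamma$, the right arrow is a weak equivalence by Corollary \ref{fg} and Theorem \ref{known} a). The functor $\mathcal E$ commutes with directed unions of groups. A countable group is an increasing union of finitely generated subgroups, and its $\ell^1$-algebra is separable and has the approximation property. So Theorem \ref{known} b) settles the countable case. Finally, every compact subset of $\ell^1(\Gamma)$ is supported in a countable subgroup. Hence $\CC^\omega(\ell^1(\Gamma))$ is the filtered colimit of the corresponding ind-complexes of the countable subgroups, and the general case follows.
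\end{proof}

\begin{theorem}\label{biv}
For every discrete group $\Gamma$ and every Banach algebra $A$ there is a natural isomorphism
$$HC^{loc}_*(\ell^1(\Gamma),A)\,\simeq\,Hom_\C\bigl(\HH_*(\Gamma),HC^{loc}_*(A)\bigr).$$
Moreover
$$HC_*^{loc}(\ell^1(\Gamma))\simeq\bigoplus_{\langle v\rangle}H_*(Z(v),\C),\qquad HC^*_{loc}(\ell^1(\Gamma))\simeq\prod_{\langle v\rangle}H^*(Z(v),\C),$$
where $\langle v\rangle$ runs through the conjugacy classes of torsion elements, and in the last formula the product is also taken over all degrees of the given parity.
\end{theorem}

\begin{proof}
As an ind-complex, $\HH_*(\Gamma)$ is a direct sum of copies of $\C$ and $\C[1]$. So the homotopy classes of morphisms from it to an ind-complex $Y$ form the space $Hom_\C(\HH_*(\Gamma),[\C,Y]_*)$. This functor of $Y$ inverts weak equivalences. It therefore also computes the morphisms in the derived ind-category. Now apply Theorem \ref{derived}.
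\end{proof}

Theorem \ref{main} follows by taking $A=\ell^1(\Gamma')$. We turn to $K$-theory.

\begin{proof}[Proof of Corollary \ref{nov}]
The assembly map is the slant product with the Mishchenko line bundle, and is natural for all group homomorphisms. Consider the composition
$$\phi_\Gamma:\ H_*(\Gamma,\C)\simeq K_*(B\Gamma)\otimes\C\to K_*(\ell^1(\Gamma))\otimes\C\overset{ch}{\longrightarrow}\HH_*(\Gamma)\to H_*(\Gamma,\C).$$
Here we have used Theorem \ref{derived}, and the last map is induced by the augmentation $\C\Gamma_{tors}\to\C$. This is a natural endomorphism of the total homology of groups. It suffices to show that it is injective.

It is injective for $\Gamma=\Z^q$. Indeed, the assembly map is then bijective, the inclusion $\ell^1(\Z^q)\subset C(\mathbb T^q)$ induces an isomorphism in $K$-theory, and the complexified Chern character of $C(\mathbb T^q)$ is an isomorphism \cite{Pu1}.

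By the theorem of Kan and Thurston \cite{KT}, every connected pointed CW complex $Y$ receives a natural homology isomorphism from an aspherical space. Transporting $\phi$ along it gives a natural endomorphism $\phi_Y$ of $H_*(Y,\C)$. By naturality it agrees with $\phi_\Gamma$ for $Y=B\Gamma$.

Suppose that $Y$ has a single vertex. Every class in $H_q(Y,\C)$ comes from the skeleton $Y^q$, so its image under $\phi_Y$ has no component of degree greater than $q$. For $q\geq1$ the collapse $Y^q\to Y^q/Y^{q-1}=\bigvee S^q$ is injective on $H_q$. Hence the component of $\phi_Y$ from degree $q$ to degree $q$ is multiplication by a scalar $\lambda_q$, namely the one for the sphere $S^q$. The same holds for $q=0$, with a point in place of the sphere. So $\phi_\Gamma$ is triangular, with diagonal entries $\lambda_q$ independent of $\Gamma$. The case $\Gamma=\Z^q$ shows that $\lambda_q\neq0$ for all $q$. Therefore $\phi_\Gamma$ is injective for every $\Gamma$.
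\end{proof}

Finally we recover the main theorem of \cite{OA}.

\begin{cor}\label{bass}
The Hattori--Stallings trace of an idempotent matrix over $\ell^1(\Gamma)$ is supported on finitely many conjugacy classes of torsion elements.
\end{cor}

\begin{proof}
Take the component of degree zero of a chain and sum its coefficients over each conjugacy class. This defines a chain map from $\CC^\omega(\ell^1(\Gamma))$ to the space of summable functions on the set of conjugacy classes, with zero differential. It sends the Chern character of an idempotent to its trace. By (\ref{zigzag}), the Chern character is represented by a cycle in some $CC_X^{(\varrho)}$. The degree zero component of such a cycle is a combination of torsion elements of the finite set $X$.
\end{proof}

\begin{thebibliography}{BCG}

\bibitem[BV]{BV} N.~Berline, M.~Vergne, Z\'eros d'un champ de vecteurs et classes caract\'eristiques \'equivariantes, Duke Math. J. 50 (1983).

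\bibitem[BCG]{BCG} G.~Besson, G.~Courtois, S.~Gallot, Entropies et rigidit\'es des espaces localement sym\'etriques de courbure strictement n\'egative, Geom. Funct. Anal. 5 (1995).

\bibitem[Bu]{Bu} D.~Burghelea, The cyclic homology of the group rings, Comment. Math. Helv. 60 (1985), 354--365.

\bibitem[CQ]{CQ} J.~Cuntz, D.~Quillen, Operators on noncommutative differential forms and cyclic homology, in: Geometry, Topology and Physics for Raoul Bott, International Press (1995), 77--111.

\bibitem[GS]{GS} V.~Ginzburg, T.~Schedler, A new construction of cyclic homology, Proc. London Math. Soc. 112 (2016).

\bibitem[Gr]{Gr} M.~Gromov, Volume and bounded cohomology, Publ. Math. IH\'ES 56 (1982).

\bibitem[JO]{JO} R.~Ji, C.~Ogle, Subexponential group cohomology and the $K$-theory of Lafforgue's algebra ${\mathcal A}_{max}(\pi)$, arXiv:1212.1678.

\bibitem[KT]{KT} D.~Kan, W.~Thurston, Every connected space has the homology of a $K(\pi,1)$, Topology 15 (1976), 253--258.

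\bibitem[Ni]{Ni} V.~Nistor, Group cohomology and the cyclic cohomology of crossed products, Invent. Math. 99 (1990).

\bibitem[Og]{Og} C.~Ogle, Polynomially bounded cohomology and the Novikov Conjecture, arXiv:1004.4680.

\bibitem[OA]{OA} OpenAI, The $\ell^1$-Bass conjecture for discrete groups, preprint, October 2026, github.com/openai/math.

\bibitem[PS]{PS} W.~de Siqueira Pedra, M.~Salmhofer, Determinant bounds and the Matsubara UV problem of many-fermion systems, Comm. Math. Phys. 282 (2008).

\bibitem[Pu]{Pu} M.~Puschnigg, Local cyclic homology of group Banach algebras I: Hyperbolic groups, arXiv:1612.07588.

\bibitem[Pu1]{Pu1} M.~Puschnigg, Diffeotopy functors of ind-algebras and local cyclic cohomology, Doc. Math. 8 (2003), 143--245.

\bibitem[Pu2]{Pu2} M.~Puschnigg, The Kadison--Kaplansky conjecture for word-hyperbolic groups, Invent. Math. 149 (2002), 153--194.

\bibitem[Pu3]{Pu3} M.~Puschnigg, Local cyclic homology of group Banach algebras of ``non-positively curved'' discrete groups, preprint (cited from memory; not used in the proofs).

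\end{thebibliography}

\end{document}
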